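\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fgl}{\mathfrak{gl}}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\CO}{\mathcal O}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\ol}{\overline}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\str}{str}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\HC}{HC}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Wh}{Wh}
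\DeclareMathOperator{\DS}{DS}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}\newtheorem{rem}[subsubsection]{Remark}

\begin{document}
\setcounter{section}{-1}
\title{On Fiebig's equivalence for affine $\fgl(m|n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the category $\CO$ for the affine Lie superalgebra $\fgl(m|n)^{(1)}$
at a non-critical level is equivalent to the category $\CO$ for its integral root subsystem.
\end{abstract}
\maketitle

\section{Introduction}

Let $\fg$ be a symmetrizable Kac-Moody Lie algebra and let $\lambda$ be a non-critical weight.
The real roots which are integral for $\lambda$ are the real roots of another Kac-Moody algebra $\ol\fg$.
By a theorem of Fiebig~\cite{F2}, the block of $\lambda$ in the category $\CO$ is equivalent to an
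integral block for $\ol\fg$. This theorem reduces many questions about admissible modules
to questions about integrable ones.

For superalgebras, Gorelik and Kac~\cite{GK} conjectured the corresponding relation between
irreducible characters and proved it in a number of cases. They name two obstacles to a general proof:
the lack of translation functors, and the lack of Enright functors for isotropic roots.
Gorelik and Serganova~\cite{GS1} compute the Duflo-Serganova functor $\DS_x$ on admissible vacuum modules.
They can use Fiebig's theorem only for the Lie algebra $\DS_x(\fg)$, and for $\fg$ itself they rely on a
character formula from~\cite{GK}. In~\cite{GS2} they develop Enright functors for non-isotropic roots.
For the finite-dimensional $\fgl(m|n)$ the equivalence is due to Cheng, Mazorchuk and Wang~\cite{CMW}.
There the integral roots come from a Levi subalgebra, which is no longer so for an affine algebra at a
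fractional level.

In this paper we prove Fiebig's theorem for $\fg=\fgl(m|n)^{(1)}$. Let $k$ be the level, assume that
$\kappa:=k+m-n\neq0$, and let $\Xi$ be any coset of the root lattice in the set of weights.
The integral roots of $\Xi$ define an algebra $\ol\fg$. If $\kappa\notin\mathbb Q$, it is a product of
finite-dimensional general linear superalgebras. If $\kappa=p/u$ in lowest terms, it is a product of affine ones,
each with $\kappa$ replaced by the integer $p$. Our main result, Theorem~\ref{main}, is an equivalence
$$\CO_\Xi(\fg)\;\cong\;\CO_\Xi(\ol\fg)$$
which matches the Verma modules and the simple modules. There is no condition on atypicality, on
regularity, on integrability or on the sign of $\kappa$. Thus extension groups and submodule lattices
are the same on both sides. For example, the lattice of ideals of the universal affine vertex superalgebra
at $\kappa=p/u$ does not depend on $u$, see Corollary~\ref{vacuum}.

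The proof uses neither translation functors nor a ``big'' projective module for $\fg$.
We deform the weight and the level, and describe a module with a Verma flag by its localizations at primes of
height one, as in~\cite{S},\cite{AJS},\cite{F2}. To transfer this description from $\fg$ to $\ol\fg$
one has to match the singular vectors in their Verma modules. We show that a matching gives an equivalence as soon
as it does so in codimension two; reductions to small codimension play a similar role in~\cite{RSVV},\cite{L}.
In codimension two we pass to a Levi subalgebra by semi-infinite restriction, a functor used by Arakawa~\cite{A}.
The main point is to find one matching which works at all primes of height two simultaneously.
It is given by the product of Gamma functions in~(\ref{defnu}).

We treat only type $A$. We do not claim that the equivalence is monoidal or that it commutes with $\DS_x$.

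In Section~\ref{s1} we fix notation and state the theorem.
In Section~\ref{s2} we study semi-infinite restriction.
In Section~\ref{s3} we reduce the theorem to codimension two.
In Section~\ref{s4} we construct the matching and complete the proof.
Section~\ref{s5} contains consequences, and the Appendix contains the computations in rank two.

\section{Preliminaries}\label{s1}

\subsection{The algebra $\fg$}
Set $N=m+n$. Fix signs $\sigma_1,\ldots,\sigma_N$, of which $m$ are equal to $1$; they give the parities of a
basis of $\CC^{m|n}$. Extend them to $\sigma_i$, $i\in\ZZ$, with period $N$.
Fix $\kappa\in\CC\setminus\{0\}$ and put $k=\kappa-(m-n)$. Let $\fg$ be the central extension of
$\fgl(m|n)[t^{\pm1}]$ given by
\begin{equation}\label{bracket}
[Xt^a,Yt^b]=[X,Y]t^{a+b}+a\delta_{a,-b}\bigl(k\str(XY)+\str X\str Y\bigr),
\end{equation}
with the derivation $d=t\partial_t$ adjoined. The central term acts as a scalar in all modules.
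The form in~(\ref{bracket}) is $\kappa\str(XY)$ minus one half of the Killing form; we call $\kappa$ the
{\em shifted level}. For $m\ne n$ the algebra~(\ref{bracket}) is the product of affine $\fsl(m|n)$ at level $k$
and a non-degenerate Heisenberg algebra.

For $1\le i,j\le N$ put $E_{i+aN,j+bN}=E_{ij}t^{b-a}$. Thus $E_{ij}$ is defined for all $i,j\in\ZZ$.
It has weight $\alpha_{ij}=\eps_i-\eps_j$, where $\eps_{i+N}=\eps_i-\delta$. The root $\alpha_{ij}$ is positive
if $i<j$, real if $i\not\equiv j \bmod N$, and even if $\sigma_i=\sigma_j$.
Let $Q$ be the root lattice, with the form given by $(\eps_i,\eps_j)=\sigma_i\delta_{ij}$ for $1\le i,j\le N$
and $(\delta,Q)=0$. Let $\fh$ be the span of the $E_{ii}$ and $d$. For $\lambda\in\fh^*$ set
$$\lambda_i=\sigma_i\lambda(E_{ii})\ \ (1\le i\le N),\qquad \lambda_{i+N}=\lambda_i-\kappa,\qquad
(\lambda,\alpha_{ij})=\lambda_i-\lambda_j .$$
In particular $(\lambda,\delta)=\kappa$.

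\subsection{The algebras $\fg_\sim$}
Let $\sim$ be an equivalence relation on $\ZZ$ which is invariant under $i\mapsto i+N$.
A class $X$ is either finite, or stable under $i\mapsto i+u_XN$ for a minimal $u_X>0$.
In the first case the $E_{ij}$ with $i,j\in X$ span an algebra $\fgl(m_X|n_X)$.
In the second case they span its loop algebra, which we extend as in~(\ref{bracket}), with $m_X,n_X$ in place of
$m,n$ and with shifted level $u_X\kappa$. We denote by $\fg_\sim$ the product of these algebras over the
classes modulo the shift by $N$, with $d$ adjoined. It has the Cartan subalgebra $\fh$, the roots $\alpha_{ij}$
with $i\sim j$, and a triangular decomposition $\fn_-\oplus\fh\oplus\fn_+$.

{\em All weights are $\rho$-shifted.} That is, we add constants to the action of $\fh$ so that a highest weight
vector $v$ of weight $\lambda$ satisfies
\begin{equation}\label{rho}
[E_{ij},E_{ji}]v=\sigma_i\Bigl((\lambda,\alpha_{ij})-\frac{\sigma_i+\sigma_j}2-\sum_{i<l<j,\ l\sim i}\sigma_l\Bigr)v
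\end{equation}
for each positive real root $\alpha_{ij}$ of $\fg_\sim$. We write $M(\lambda)$, $M^\sharp(\lambda)$, $L(\lambda)$
for the Verma module, its dual and its simple quotient, and $v_\lambda$ for the generator of $M(\lambda)$.

\subsection{The main theorem}
Fix $\Xi\in\fh^*/Q$. For $\fa=\fg_\sim$ let $\CO_\Xi(\fa)$ be the category of $\fh$-semisimple,
$\fn_+$-locally finite $\fa$-modules with weights in $\Xi$. We let the weight of a vector determine its parity.

Call a root $\alpha$ {\em integral} if $(\lambda,\alpha)\in\ZZ$ for $\lambda\in\Xi$; this does not depend on $\lambda$.
Let $\ol\fg=\fg_\sim$, where $i\sim j$ means $\lambda_i-\lambda_j\in\ZZ$. Objects attached to $\ol\fg$ carry a bar.
If $\kappa\notin\mathbb Q$, all classes are finite. If $\kappa=p/u$ in lowest terms with $u>0$, then $u_X=u$ for all $X$.

\begin{thm}\label{main}
There is a $\CC$-linear equivalence $\CO_\Xi(\fg)\to\CO_\Xi(\ol\fg)$ which sends $M(\lambda)$ to
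$\ol M(\lambda)$ and $L(\lambda)$ to $\ol L(\lambda)$ for every $\lambda\in\Xi$.
\end{thm}

\subsection{Deformation}\label{deform}
Let $R=\CC[[\tau_1,\ldots,\tau_N,\tau_\delta]]$ and let $K$ be its field of fractions. Over an $R$-algebra we replace
$\lambda_i$ by $\lambda_i+\tau_i$ and $\kappa$ by $\kappa+\tau_\delta$, and we still label weights by $\Xi$.
Then $(\lambda,\alpha)$ is replaced by
$$\lambda_\alpha:=(\lambda,\alpha)+\tau_\alpha\in R,$$
where $\alpha\mapsto\tau_\alpha$ is an injective linear map from $Q\otimes\CC$ to linear forms.
We abbreviate $\lambda_{\alpha_{ij}}$ to $\lambda_{ij}$. For a prime $\fp\subset R$ the lattice
$Q_\fp=\{\alpha\in Q\mid\tau_\alpha\in\fp\}$ has rank at most the height of $\fp$.

Let $\fa=\fg_\sim$. Denote by $\CO_\fp(\fa)$ the deformed category over $R_\fp$, and by $\cC_\fp(\fa)$ the exact subcategory
of modules with a finite Verma flag. These are the modules which are graded free of finite rank over
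$\cU(\fn_-)\otimes R_\fp$, so $\cC_\fp(\fa)$ is closed under direct summands and kernels of surjections.
For $C\subset\Xi$ let $\cC_\fp(\fa)_C$ consist of the modules with a flag of $M(\lambda)$'s, $\lambda\in C$.
We call $C$ {\em closed} if $\cC_\fp(\fa)=\cC_\fp(\fa)_C\oplus\cC_\fp(\fa)_{\Xi\setminus C}$.
For every $\fa$ we order $\Xi$ by the positive roots of $\fg$.

We use the following standard facts. For (O1) and (O2) see~\cite{F1}, \S2 and~\cite{R}, \S4; the proofs use only the
PBW theorem and the duality, and they apply to $\fa$ without change.

(O1) The modules with weights $\le\omega$ form a category generated by projective objects which lie in $\cC_\fp(\fa)$.
For $\mu\le\omega$ there is such a projective $P(\mu)\twoheadrightarrow M(\mu)$ whose flag contains each $M(\lambda)$,
$\lambda\le\omega$, exactly $[M(\lambda):L(\mu)]$ times. The multiplicity is computed over the residue field of $R_\fp$.

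(O2) Take the modules with weights $\le\omega$ and finitely generated weight spaces, modulo the Serre subcategory
of those with no weights $\ge\omega'$. This is a split highest weight category $\CO_\fp[\omega',\omega]$ with standard objects
$M(\lambda)$ and costandard objects $M^\sharp(\lambda)$, $\omega'\le\lambda\le\omega$.
It has the same $\Hom$ and $\Ext^1$ as $\CO_\fp(\fa)$ between modules with Verma flags in this interval.
Each such module has a finite coresolution by tilting objects in which all kernels have Verma flags.

(O3) The Sugawara construction gives a Casimir operator. Its eigenvalues on $M(\lambda)$ and $M(\lambda-\alpha)$ differ by
$2\lambda_\alpha-(\alpha,\alpha)$ for $\alpha$ in the root lattice of $\fa$.
This is a unit of $R_\fp$ unless $\alpha\in Q_\fp$. Hence each coset of $Q_\fp$ is closed.
In particular, for $M\in\cC_\fp(\fa)$ one has
$$M\otimes K=\bigoplus_\lambda V_\lambda(M)\otimes M(\lambda),\qquad V_\lambda(M):=\Hom(M(\lambda),M\otimes K).$$

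\section{Semi-infinite restriction}\label{s2}

\subsection{The complex}
Let $\fa=\fg_\sim$ and let $\xi:Q\to\mathbb R$ be additive, with $\xi(\delta)\ge0$.
Write $\fa=\fu'\oplus\fl\oplus\fu$, where $\xi$ is negative, zero and positive on the three summands,
and put $\fu_\pm=\fu\cap\fn_\pm$. Let $i\approx j$ mean that $i\sim j$ and $\xi(\alpha_{ij})=0$.
Then $\fl$ coincides with $\fg_\approx$ up to the central term.

Let $\cF=S(\Pi\fu_-)\otimes S(\Pi\fu_+^*)$ be the ghost Fock space, with $\fu_-$ in degree $-1$ and $\fu_+^*$ in degree $1$.
The semi-infinite complex of $\fu$ with coefficients in $M$ is $M\otimes\cF$, with the differential
$$\sum_a\pm x_a\otimes\phi^a-\frac12\sum_{a,b,c}\pm f_{ab}^c\,\phi^a\phi^b\phi_c ,$$
see~\cite{Fe},\cite{FGZ}, and~\cite{KW} for the signs. Here the $x_a$ are root vectors forming a basis of $\fu$,
the $f_{ab}^c$ are the structure constants, and $\phi^a,\phi_a$ are the ghosts.
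There is no anomaly, since $\xi>0$ on $\fu$. Each weight space of $\cF$ is finite-dimensional, and all its weights are $\le0$.

The algebra $\fl$ acts projectively on $\cF$ by normally ordered quadratic operators, and the total action
on $M\otimes\cF$ commutes with the differential. The ghosts change the central term as follows.
For a positive real root $\alpha_{ij}$ of $\fl$, each $l$ with $i<l<j$, $l\sim i$, $l\not\approx i$ gives one pair of ghosts which
$E_{ji}$ creates from $1\in\cF$. So $[E_{ij},E_{ji}]$ acts on $1$ by $\sigma_i\sum\sigma_l$, summed over these $l$.
If $\xi(\delta)=0$, the ghosts add to the form in~(\ref{bracket}) one half of the difference of the Killing forms of
the finite parts of $\fa$ and $\fl$. Therefore $M\otimes\cF$ is a $\fg_\approx$-module satisfying
convention~(\ref{rho}), and $v_\lambda\otimes1$ has weight $\lambda$. From now on $\fl$ means $\fg_\approx$.

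Fix a subset $C\subset\Xi$ on which $\xi$ is constant, that is, $\xi(\lambda-\mu)=0$ for $\lambda,\mu\in C$.
We denote by $H^i(M)$ the part of the $i$-th cohomology whose weights $\eta$ satisfy $\xi(\eta-\lambda)=0$ for $\lambda\in C$.
We put $\Res_\xi=H^0$.

On the elements of $\cU(\fn_-)$ of $\xi$-degree zero, let $\HC_\xi$ be the projection to $\cU(\fn_-\cap\fl)$ along
$\fu_-\cU(\fn_-)$. By the PBW theorem it is also the projection along $\cU(\fn_-)(\fn_-\cap\fu')$.
If $\xi$ and $\eta$ both vanish on the weight of $\theta$, then for small $\epsilon>0$
\begin{equation}\label{trans}
\HC_{\xi+\epsilon\eta}(\theta)=\HC_\eta(\HC_\xi(\theta)),
\end{equation}
where $\HC_\eta$ is taken in $\fl$.

\begin{lem}\label{resverma}
Over any $R$-algebra and for $\lambda\in C$, the modules $H^i(M(\lambda))$ and $H^i(M^\sharp(\lambda))$ vanish for $i\ne0$, and
$$\Res_\xi M(\lambda)=M_\fl(\lambda),\qquad \Res_\xi M^\sharp(\lambda)=M^\sharp_\fl(\lambda).$$
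For $\mu\in C$, the functor $\Res_\xi$ sends a homomorphism $v_\mu\mapsto\theta v_\lambda$ to
$v_\mu\mapsto\HC_\xi(\theta)v_\lambda$.
\end{lem}

\begin{proof}
Filter $M(\lambda)\otimes\cF$ by the height of the weight of the factor $S(\Pi\fu_+^*)$.
This filtration is finite in each weight. The terms of the differential which preserve this height are
the homology differential of $\fu_-$ with coefficients in $M(\lambda)$ and the cohomology differential of $\fu_+$ with
trivial coefficients; all other terms increase its absolute value.
Since $M(\lambda)$ is free over $\cU(\fu_-)$, the first page of the spectral sequence is
$$\cU(\fn_-\cap\fl)\,\cU(\fn_-\cap\fu')v_\lambda\otimes H^\bullet(\fu_+).$$
The weights of $\fn_-\cap\fu'$ and of $\fu_+^*$ have negative $\xi$-degree. So only $\cU(\fn_-\cap\fl)v_\lambda$ survives
in the $\xi$-degree of $\lambda$. Hence $H^i=0$ for $i\neq 0$, and taking the coefficient of $1\in\cF$ modulo
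$\fu_-M(\lambda)$ is a bijection $H^0\to\cU(\fn_-\cap\fl)v_\lambda$.
This bijection commutes with $\fn_-\cap\fl$, so $H^0$ is the Verma module generated by $v_\lambda\otimes1$.
It sends the class of a cocycle $\theta v_\lambda\otimes1$ to $\HC_\xi(\theta)v_\lambda$, which gives the last assertion.

For $M^\sharp(\lambda)$, filter by the height of the weight of $S(\Pi\fu_-)$. This module is cofree over $\cU(\fu_+)$, so the first page is
$M^\sharp(\lambda)^{\fu_+}\otimes H_\bullet(\fu_-)$. The first factor is dual to $\cU(\fn_+\cap\fl)\cU(\fn_+\cap\fu')$.
The weights of $(\fn_+\cap\fu')^*$ and of $\fu_-$ have positive $\xi$-degree.
Hence $H^i=0$ for $i\ne0$, and $H^0$ is cofree of rank one over $\cU(\fn_+\cap\fl)$ with highest weight $\lambda$.
Thus $H^0=M_\fl^\sharp(\lambda)$.
\end{proof}

\subsection{Restriction is an equivalence}

\begin{prop}\label{resequiv}
Let $C$ be closed for $\cC_\fp(\fa)$ and let $\xi$ be constant on $C$. Then
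$\Res_\xi:\cC_\fp(\fa)_C\to\cC_\fp(\fl)_C$ is an exact equivalence, and it is bijective on $\Ext^1$.
\end{prop}

\begin{proof}
If $M$ has no weights $\ge\omega'$, then neither has $M\otimes\cF$. So the $H^i$ descend to a cohomological functor between
the categories $\CO_\fp[\omega',\omega]$ for $\fa$ and $\fl$. We work in the direct summand of the first category which corresponds to $C$.

By Lemma~\ref{resverma}, $\Res_\xi$ is exact on objects with standard flags and on objects with costandard flags,
and it preserves both classes. It sends the canonical map $M(\lambda)\to M^\sharp(\lambda)$ to the canonical map.
There are no other maps, and no extensions, from standard to costandard objects. Induction on both flags now shows that
$$\Hom(M,T)\to\Hom(\Res_\xi M,\Res_\xi T)$$
is bijective if $M$ has a standard flag and $T$ has a costandard one.

Let $M'$ have a standard flag and let $M'\to T^\bullet$ be a tilting coresolution as in (O2). Then $\Res_\xi T^\bullet$ is a
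tilting coresolution of $\Res_\xi M'$. These coresolutions compute $\Ext^\bullet(M,M')$ and
$\Ext^\bullet(\Res_\xi M,\Res_\xi M')$, so the two are isomorphic.
Since the interval is arbitrary, $\Res_\xi$ is bijective on $\Hom$ and $\Ext^1$ in $\cC_\fp(\fa)_C$.
Essential surjectivity follows by induction on the length of a flag.
\end{proof}

\section{Reduction to codimension two}\label{s3}

\subsection{Primes of height one}
An {\em edge} is a pair $e=(\lambda,\mu)$ in $\Xi$ with $\mu=\lambda-s\gamma$, where $\gamma=\alpha_{ij}$ is a positive real root,
$s\in\ZZ_{>0}$, and
\begin{itemize}
\item either $\gamma$ is even and $(\lambda,\gamma)=s\sigma_i$,
\item or $\gamma$ is odd, $s=1$ and $(\lambda,\gamma)=0$.
\end{itemize}
We put $\fq_e=(\tau_\gamma)$. We call $e$ a $\fp$-edge if $\fq_e\subset\fp$, and an edge of $\fa$ if $\gamma$ is a root of $\fa$.
The root of an edge is integral, so $\fg$ and $\ol\fg$ have the same edges.

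For an edge $e$ of $\fa$, let $\Theta_e(\fa)$ be the space of $\theta\in\cU(\fn_-)$, with coefficients in the residue field of $R_{\fq_e}$,
such that $\theta v_\lambda$ is a singular vector of weight $\mu$. Over $R_{\fq_e}$ such a $\theta$ defines an extension
$$E(\theta)=\{(x,y)\in M(\lambda)\oplus M(\mu)\mid x\equiv\theta(y)\bmod\fq_e\}$$
of $M(\mu)$ by $\tau_\gamma M(\lambda)\cong M(\lambda)$. Here we view $\theta$ as a homomorphism between the reductions modulo $\fq_e$.

We call $\xi$ {\em adapted} to $\gamma$ if $\xi(\delta)>0$ and $\pm\gamma$ are the only roots of $\fg$ killed by $\xi$.
In this case we define $\pi_\xi(\theta)$ by $\HC_\xi(\theta)=\pi_\xi(\theta)E_{ji}^s$.

\begin{lem}\label{height1}
Let $\fq$ be a prime of height one.

(i) In $\cC_\fq(\fa)$ one has $\Ext^1(M(\mu),M(\lambda))=0$ unless $e=(\lambda,\mu)$ is a $\fq$-edge of $\fa$.
In that case $\theta\mapsto E(\theta)$ identifies this group with $\Theta_e(\fa)$.
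The space $\Theta_e(\fa)$ is one-dimensional, and $\pi_\xi$ is non-zero on it for each adapted $\xi$.

(ii) The category $\cC_\fq(\fa)$ is equivalent to the category of the following data: free $R_\fq$-modules $V^\fq_\lambda$ of finite total rank,
and maps $\partial_e:V^\fq_\mu/\fq\to V^\fq_\lambda/\fq\otimes\Theta_e(\fa)$ for the $\fq$-edges, such that the composition along two
consecutive edges is zero. The $V_\lambda^\fq\subset V_\lambda(M)$ are the multiplicity spaces of the Verma flag, and the $\partial_e$ are its extension classes.
\end{lem}

\begin{proof}
Take $\xi$ which kills exactly the roots lying in $Q_\fq$ and vanishes on $Q_\fq$, with $\xi(\delta)\geq0$.
By (O3) and Proposition~\ref{resequiv} we may replace $\fa$ by $\fl$.
If $\fl$ has no real roots, it is $\fh$ or a non-degenerate Heisenberg extension of $\fh$, and there are no extensions.
Otherwise $\fl$ is $\fgl(2)$, $\fgl(0|2)$ or $\fgl(1|1)$ plus an abelian summand. Then the $\fq$-edges form disjoint pairs
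in the even case and chains $\lambda+\ZZ\gamma$ in the odd case. A direct check in these algebras shows that the only extensions
between Verma modules are the $E(cE_{ji}^s)$, and that every module with a Verma flag is a direct sum of Verma modules and of such
extensions. The maps between these modules are the maps over $K$ which preserve the $V_\lambda^\fq$ and commute with the $\partial_e$.
This proves the lemma for $\fl$.

For $\fa$, the group $\Ext^1(M(\mu),M(\lambda))$ is therefore killed by $\tau_\gamma$. The exact sequence for multiplication by $\tau_\gamma$ on
$M(\lambda)$ identifies it with $\Theta_e(\fa)$. Finally, $\Res_\xi E(\theta)=E(\HC_\xi(\theta))$ by Lemma~\ref{resverma}.
\end{proof}

Let $C$ be a connected component of the graph of $\fp$-edges of $\fa$, and let $M\in\cC_\fp(\fa)$.
The projection of $M\otimes K$ onto its summands with $\lambda\in C$ preserves $M_\fq$ for all $\fq\subset\fp$ of height one.
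The weight spaces of $M$ are free, so $M=\bigcap_\fq M_\fq$. Hence {\em $C$ is closed}.

\subsection{Matchings}\label{match}
Let $\fa,\fb$ be two algebras of the form $\fg_\sim$ with the same $\fp$-edges in a set $C$ which is closed for $\fa$.
A {\em matching} is a family of linear isomorphisms $\nu_e:\Theta_e(\fa)\to\Theta_e(\fb)$, indexed by these edges.

Let $M\in\cC_\fp(\fa)_C$ and let $\fq\subset\fp$ have height one. By Lemma~\ref{height1} the data $(V_\lambda^\fq,\nu_e\partial_e)$
define a $\fb$-module $\Phi_{\nu,\fq}(M_\fq)$. It is a lattice in $\bigoplus V_\lambda(M)\otimes M_\fb(\lambda)$. We set
$$\Phi_\nu(M)=\bigcap_{\fq\subset\fp}\Phi_{\nu,\fq}(M_\fq).$$
For almost all $\fq$ the lattice is the localization of one fixed direct sum of Verma modules. So the weight spaces of $\Phi_\nu(M)$ are
finitely generated and reflexive, and $\Phi_\nu$ commutes with localization.
The functor $\Phi_\nu$ is left exact and fully faithful, and $\Phi_\nu(M(\lambda))=M_\fb(\lambda)$.

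We call $\nu$ {\em regular at $\fp$} if $\Phi_\nu$ and $\Phi_{\nu^{-1}}$ preserve modules with Verma flags and their short exact
sequences. They are then mutually inverse exact equivalences. Regularity can be checked on each connected component,
and it is preserved by composition and inversion. We note two more properties.

(M1) Let $B:C\to R_\fp^\times$ be any function. Replacing $\nu_e$ by $B(\lambda)B(\mu)^{-1}\nu_e$ does not affect regularity.
Indeed, rescaling each $V_\lambda(M)$ by $B(\lambda)$ identifies the two functors.
We call a family $B(\lambda)B(\mu)^{-1}\bmod\fq_e$ a {\em coboundary}.

(M2) In the situation of Proposition~\ref{resequiv}, the maps $\HC_\xi:\Theta_e(\fa)\to\Theta_e(\fl)$ form a regular matching.
Indeed, $\Res_\xi M$ is the intersection of its localizations, and these have the data $(V_\lambda^\fq,\HC_\xi\partial_e)$.
So $\Phi_{\HC_\xi}=\Res_\xi$.

\begin{prop}\label{codim2}
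A matching between $\fg$ and $\ol\fg$ which is regular at all primes of height at most two is regular at the maximal ideal of $R$.
\end{prop}

\begin{proof}
Let $0\to M'\to M\to M''\to0$ be an exact sequence of modules with Verma flags over $R$, and suppose that $\Phi_\nu(M')$ and
$\Phi_\nu(M'')$ have Verma flags. In a fixed weight we get an exact sequence
$$0\to F'\to F\to F''\to Z\to0,$$
where $F',F''$ are free and $F$ is reflexive. By assumption $Z$ is supported in codimension at least three, so $\Ext^2_R(Z,R)=0$.
Let $J$ be the image of $F$ in $F''$. Then $\Ext^1_R(J,R)=0$, so $F\cong F'\oplus J$ and $J$ is reflexive.
Since $J$ and $F''$ agree in codimension one, $Z=0$.
Thus $\Phi_\nu$ preserves this exact sequence, and $\Phi_\nu(M)$ has a Verma flag.
Induction on the length of a flag completes the proof for $\nu$. The same argument applies to $\nu^{-1}$.
\end{proof}

\section{The matching between $\fg$ and $\ol\fg$}\label{s4}

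\subsection{Definition}
Fix $\lambda^0\in\Xi$. For a non-integral positive real root $\alpha=\alpha_{bc}$ and $\lambda\in\Xi$ set
$$F_\alpha(\lambda)=(-1)^{\lambda_b-\lambda^0_b}\;\Gamma(\lambda_\alpha+1)^{\sigma_b\sigma_c}\in R^\times .$$
Here $\lambda_b-\lambda_b^0$ is an integer, and $\Gamma$ stands for its Taylor series at the non-integer point $(\lambda,\alpha)+1$.
For integral $\alpha$ set $F_\alpha=1$. If $\xi(\delta)>0$, the set $I(\xi)=\{\alpha>0\mid\xi(\alpha)<0\}$ is finite and consists of real roots.

Let $e=(\lambda,\mu)$ be an edge with the root $\gamma$, and let $\xi$ be adapted to $\gamma$. We define
$\nu_e:\Theta_e(\fg)\to\Theta_e(\ol\fg)$ by
\begin{equation}\label{defnu}
\pi_\xi(\theta)=P_\xi(e)\;\ol\pi_\xi(\nu_e\theta),\qquad
P_\xi(e):=\prod_{\alpha\in I(\xi)}\frac{F_\alpha(\lambda)}{F_\alpha(\mu)}\bmod\fq_e .
\end{equation}

\begin{lem}\label{indep}
The map $\nu_e$ does not depend on $\xi$.
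\end{lem}

\begin{proof}
Write $\gamma=\alpha_{ij}$ and $\mu=\lambda-s\gamma$. The adapted $\xi$ form the complement of a locally finite hyperplane arrangement in
the half-space $\{\xi(\gamma)=0,\ \xi(\delta)>0\}$. It is enough to cross one wall at a generic point $\xi_0$.
The roots killed by $\xi_0$ form a finite system $\Delta_0$ of rank two. Either all its roots are integral, or only $\pm\gamma$ are.
By~(\ref{trans}) and Lemma~\ref{resverma}, the change of $\pi_\xi$ can be computed in the Levi subalgebra of $\xi_0$.

If all roots of $\Delta_0$ are integral, then $\fg$ and $\ol\fg$ have the same Levi subalgebra. So $\pi_\xi$ and $\ol\pi_\xi$ change
by the same factor, and $P_\xi$ does not change. Otherwise $\ol\pi_\xi$ does not change, and we must show that $\pi_\xi$ and $P_\xi$
change by the same factor. There are three cases.

(a) $\Delta_0=\{\pm\gamma,\pm\alpha_{bc}\}$, where $b,c\not\equiv i,j$. Then neither $\pi_\xi$ nor $P_\xi$ changes.

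(b) $\Delta_0$ is the root system on the indices $i,j,l$, where $l>j$ or $l<i$. Then $\gamma$ is simple in $\Delta_0$, so $\pi_\xi$ does not change.
The other two positive roots enter or leave $I(\xi)$ together. If $\gamma$ is even, passing from $\lambda$ to $\mu$ interchanges the
arguments of their Gamma functions, and the exponents are equal. If $\gamma$ is odd, the two arguments are equal and the exponents are
opposite. The sign factors contribute $(-1)^{2s}$ or $1$. So $P_\xi$ does not change.

(c) $\Delta_0$ is the root system on the indices $i<l<j$. On crossing the wall, $\alpha_{il}\in I(\xi)$ is replaced by $\alpha_{lj}$.
By Lemma~\ref{three}, $\pi_\xi$ is multiplied by $(\lambda_{lj}/\mu_{lj})^{c}$, where $c=\sigma_l\sigma_j$.
Put $x=\lambda_{il}$ and $y=\mu_{il}=x-s\sigma_i$. We have $\Gamma(1-y)/\Gamma(1-x)=(-1)^s\Gamma(x)/\Gamma(y)$.
If $\gamma$ is even, then $\lambda_{lj}=-y$ and $\mu_{lj}=-x$ modulo $\fq_e$, and $P_\xi$ is multiplied by
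$$\Bigl(\frac{\Gamma(1-y)}{\Gamma(1-x)}\Bigr)^{c}\cdot(-1)^s\Bigl(\frac{\Gamma(x+1)}{\Gamma(y+1)}\Bigr)^{-c}=\Bigl(\frac yx\Bigr)^c .$$
If $\gamma$ is odd, then $\lambda_{lj}=-x$, $\mu_{lj}=-y$ and $\sigma_i\sigma_l=-c$, and $P_\xi$ is multiplied by
$$\Bigl(\frac{\Gamma(1-x)}{\Gamma(1-y)}\Bigr)^{c}\cdot(-1)\Bigl(\frac{\Gamma(x+1)}{\Gamma(y+1)}\Bigr)^{c}=\Bigl(\frac xy\Bigr)^c .$$
In both cases the factor is $(\lambda_{lj}/\mu_{lj})^c$.
\end{proof}

\subsection{Regularity in codimension two}

\begin{prop}\label{regular}
The matching~(\ref{defnu}) is regular at every prime $\fp$ of height at most two.
\end{prop}

Let $C$ be a connected component of the graph of $\fp$-edges, and let $V$ be the span of the roots of its edges. Then $\dim V\le2$.
Choose $\xi_0$ with $\xi_0(\delta)\ge0$ and with kernel $V\cap Q$. Let $\fl$ and $\ol\fl$ be the Levi subalgebras of $\xi_0$ in $\fg$ and $\ol\fg$.
By (M2) it is enough to prove that the matching
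$$\nu'=\ol{\HC}_{\xi_0}\circ\nu\circ\HC_{\xi_0}^{-1}$$
between $\fl$ and $\ol\fl$ is regular. For an edge $e$ of $C$ with the root $\gamma$ we compute $\nu_e$ using an adapted
$\xi=\xi_0+\epsilon\eta$, where $\eta(\gamma)=0$, $\eta(\delta)>0$ and $\epsilon>0$ is small. This is allowed by Lemma~\ref{indep}.
By~(\ref{trans}),
\begin{equation}\label{nuprime}
\pi_\eta(\theta)=P_\xi(e)\,\ol\pi_\eta(\nu'_e\theta)\qquad\text{for }\theta\in\Theta_e(\fl).
\end{equation}

\subsubsection{The case $\delta\notin V$}
Here $\xi_0(\delta)>0$. The space $V$ is spanned by at most two integral roots, and it projects injectively modulo $\delta$.
In type $A$ each root in $V$ is then an integral combination of these roots. So all roots in $V$ are integral and $\fl=\ol\fl$.
The sets $I(\xi)$ and $I(\xi_0)$ differ only by roots of $\fl$. Hence $P_\xi(e)=B(\lambda)/B(\mu)$ for
$B=\prod_{\alpha\in I(\xi_0)}F_\alpha$. By~(\ref{nuprime}), $\nu'$ is the identity multiplied by a coboundary. It is regular by (M1).

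\subsubsection{The case $\delta\in V$}
The roots of the edges of $C$ lie in $\pm\gamma+\ZZ\delta$, and two of them are not proportional. We claim that they are even.
Indeed, the odd roots in $\pm\gamma+\ZZ\delta$ would be mutually orthogonal, so $(\lambda,\beta)$ would be constant on $C$ for each of them.
Since $\kappa\neq0$, it could vanish for at most one pair $\pm\beta$.

Thus each of $\fl,\ol\fl$ is an affine $\fgl_2$ times a Heisenberg algebra. Let $\sigma$ be the common sign of the indices of this $\fgl_2$.
Let $\psi$ be the character of $\cU(\fn_-)$ which equals $1$ on the two simple negative matrix units and $0$ on the other root spaces.
By Proposition~\ref{dihedral}, the matching between $\fl$ and $\ol\fl$ which preserves $\psi$ is regular.
So it is enough to show that $\psi(\theta)/\ol\psi(\nu'_e\theta)$ is a coboundary.

Let $I_e$ be the set of non-integral roots of $\fl$ in $I(\xi)$, and let $J_e$ be the set of roots in $I(\xi)$ which are not roots of $\fl$.
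Apply Lemma~\ref{sl2} to $\fl$ and to $\ol\fl$. The factors for integral roots cancel, and~(\ref{nuprime}) gives
\begin{equation}\label{twoprod}
\frac{\psi(\theta)}{\ol\psi(\nu'_e\theta)}=\prod_{\alpha\in J_e}\frac{F_\alpha(\lambda)}{F_\alpha(\mu)}\cdot
\prod_{\alpha\in I_e}\frac{\Gamma(\lambda_\alpha+1)\,\Gamma(-\sigma\lambda_\alpha)}{\Gamma(\mu_\alpha+1)\,\Gamma(-\sigma\mu_\alpha)} .
\end{equation}
In the second product the signs $(-1)^s$ from $F_\alpha$ and from Lemma~\ref{sl2} have cancelled.
We show that each of the two products is a coboundary, using the following construction of Barnes type.

Let $D$ be a set of real roots which is stable under translation by $\delta$ and under the reflections $r_\gamma$ in the real roots of $\fl$.
For $\alpha\in D$ let $f_\alpha$ be a choice of an invertible formal germ at each point of $\CC$. Assume that $f_\alpha$ does not change when $\alpha$ is
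translated or reflected. Then
\begin{equation}\label{barnes}
e\ \longmapsto\prod_{\alpha\in D,\ \alpha>0>r_\gamma\alpha}\frac{f_\alpha(\lambda_\alpha)}{f_\alpha(\mu_\alpha)}\qquad\text{is a coboundary.}
\end{equation}
To see this, choose $G_\alpha(x;z,w)\in\CC[[z,w]]^\times$ for $x\in\CC$, with the same invariance in $\alpha$, such that
$$G_\alpha(x;z,w)=f_\alpha(x+z)\,G_\alpha(x+\kappa;z+w,w).$$
Since $\kappa\ne0$, this can be solved recursively along each coset of $\ZZ\kappa$.
Write $G_\alpha(\lambda_\beta)$ for $G_\alpha((\lambda,\beta);\tau_\beta,\tau_\delta)$. Put $B(\lambda)=\prod G_\alpha(\lambda_\alpha)$,
where $\alpha$ runs over the lowest positive roots of the finitely many $\delta$-strings in $D$.
Modulo $\fq_e$ one has $\mu_\alpha=\lambda_{r_\gamma\alpha}$, so $B(\mu)$ is the same product for the half-strings of $r_\gamma D^+$.
The quotient $B(\lambda)/B(\mu)$ telescopes to the product of the $f_\beta(\lambda_\beta)$ over $\beta\in D^+\setminus r_\gamma D^+$,
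divided by their product over $r_\gamma D^+\setminus D^+$. This is~(\ref{barnes}).

For the first product in~(\ref{twoprod}) take $D=\{\alpha\mid\xi_0(\alpha)<0\}$. For $\alpha=\alpha_{bc}\in D$ let $f_\alpha=1$ near the integers.
Near other points let $f_\alpha(x)=e^{\pi ix}\Gamma(x+1)^{\sigma_b\sigma_c}$ if $b$ is an index of the $\fgl_2$, and
$f_\alpha(x)=\Gamma(x+1)^{\sigma_b\sigma_c}$ if it is not. Since $b$ and $c$ are not both indices of the $\fgl_2$, we have
$F_\alpha(\lambda)/F_\alpha(\mu)=f_\alpha(\lambda_\alpha)/f_\alpha(\mu_\alpha)$.
For small $\epsilon$ the set $J_e$ lies in $D$ and contains all $\alpha\in D$ with $\alpha>0>r_\gamma\alpha$.
The rest of $J_e$ is $r_\gamma$-stable, because $\xi$ is $r_\gamma$-invariant, so it contributes $1$. Thus~(\ref{barnes}) applies.

In the second product $\lambda_\alpha-\mu_\alpha=2s\sigma$ is even. If $\sigma=1$, each factor is $1$ by the reflection formula for $\Gamma$.
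Let $\sigma=-1$. Take for $D$ the set of real roots of $\fl$, and let $f_\alpha(x)$ be $\Gamma(x+1)$ away from the integers and $1$ near them.
The non-integral $\alpha\in D$ with $\alpha>0>r_\gamma\alpha$ are the $\alpha\in I_e$ and the roots $\alpha'=-r_\gamma\alpha$, $\alpha\in I_e$. One has
$$\frac{\Gamma(\lambda_{\alpha'}+1)}{\Gamma(\mu_{\alpha'}+1)}=\frac{\Gamma(1-\mu_\alpha)}{\Gamma(1-\lambda_\alpha)}
=\frac{\Gamma(\lambda_\alpha)}{\Gamma(\mu_\alpha)} .$$
So the second product is also of the form~(\ref{barnes}). This proves Proposition~\ref{regular}.\qed

\subsection{Proof of Theorem~\ref{main}}
By Propositions~\ref{codim2} and~\ref{regular}, $\Phi_\nu$ is an $R$-linear exact equivalence, with exact inverse, between the categories of
$\fg$-modules and $\ol\fg$-modules with Verma flags over $R$. It preserves the Verma modules.
For each $\omega$ it therefore matches the projective objects among the modules with a Verma flag and with weights $\le\omega$.
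By (O1) these generate the categories of all deformed modules with weights $\le\omega$. Hence $\Phi_\nu$ extends, uniquely up to a unique isomorphism,
to an equivalence between the latter categories. By uniqueness, the extensions for different $\omega$ are compatible.
Every module is the directed union of its submodules with weights $\le\omega$, so we obtain an $R$-linear equivalence of the whole deformed categories.

The category $\CO_\Xi$ consists of the objects killed by the maximal ideal of $R$, so it is preserved.
The module $M(\lambda)$ is the reduction of the deformed Verma module, and $L(\lambda)$ is its unique simple quotient.
Thus they are sent to $\ol M(\lambda)$ and $\ol L(\lambda)$.\qed

\section{Consequences}\label{s5}

\subsection{Verma modules}
By Theorem~\ref{main}, the modules $M(\lambda)$ and $\ol M(\lambda)$ have isomorphic lattices of submodules, and singular vectors of the same weights.
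The groups $\Ext^i$ between Verma modules and simple modules in $\CO_\Xi$ agree for all $i$.
Since the multiplicities $[M(\lambda):L(\mu)]$ agree, we also get
$$\frac{\ch L(\lambda)}{\ch M(\lambda)}=\frac{\ch\ol L(\lambda)}{\ch\ol M(\lambda)},$$
which is the relation proposed in~\cite{GK}, written for our algebra $\ol\fg$.

\begin{rem}
For a single block one can sometimes use a smaller algebra than $\ol\fg$. Suppose that no edge of a connected component $C$ has an odd root in a given
factor of $\ol\fg$. Let $\xi$ be the $\ZZ$-grading of this factor whose zero component is its even part. Then $\xi$ is constant on $C$, and
Proposition~\ref{resequiv} replaces this factor by its even part.
\end{rem}

\subsection{Vacuum modules}
Let $Vac^\kappa$ be the vacuum module over $\fg$ of shifted level $\kappa$. Its submodules are the ideals of the universal affine vertex superalgebra.
Let $\theta_0=\alpha_{1N}$ be the highest root of $\fgl(m|n)$.

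\begin{cor}\label{vacuum}
Let $\kappa=p/u$, where $p\ne0$ and $u>0$ are coprime integers.

(i) The lattices of submodules of $Vac^{p/u}$ and of $Vac^{p}$ are isomorphic.

(ii) Let $m>n\ge1$, $\sigma_1=\sigma_N=1$, and let $k':=p-(m-n)\ge0$, so that $k$ is a principal admissible level.
Then the maximal proper submodule of $Vac^{p/u}$ is generated by one singular vector. Its weight is lower than that of the vacuum vector by
$(k'+1)(u\delta-\theta_0)$.
\end{cor}

\begin{proof}
Let $\lambda$ be the weight of the vacuum vector. By~(\ref{rho}) all roots of $\fgl(m|n)$ are integral, so $\ol\fg$ is the affinization of $\fgl(m|n)$
in the variable $t^u$, of shifted level $p$. For a simple root $\alpha$ of $\fgl(m|n)$ the space $\Hom(M(\lambda-\alpha),M(\lambda))$ is one-dimensional,
and the vacuum module is the quotient of $M(\lambda)$ by the images of all these maps. The same holds for $\ol\fg$.
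So the equivalence sends $Vac^{p/u}$ to $Vac^p$, which gives (i).

Under the assumptions of (ii), the maximal proper submodule of $Vac^p$ is generated by the $(k'+1)$-st power of the negative affine simple root vector
applied to the vacuum vector. For $\fsl(m|n)$ this is~\cite{GS1}, \S2.1.1, which is based on~\cite{GK}; the Heisenberg factor is irreducible.
So this submodule is a quotient of $\ol M(\lambda-(k'+1)(u\delta-\theta_0))$, and (ii) follows from Theorem~\ref{main}.
\end{proof}

Part (ii) is the property called (A1) in~\cite{GS1}, \S4.4. There it is needed for the Lie algebra $\DS_x(\fg)$ and is deduced from~\cite{F2}.

\section{Appendix}

\subsection{Three indices}
Let $\fl$ be the Levi subalgebra on indices $i<l<j$, pairwise distinct modulo $N$. Put $f_1=E_{li}$, $f_2=E_{jl}$ and $f=E_{ji}=[f_2,f_1]$.
Let $e=(\lambda,\mu)$ be an edge with $\mu=\lambda-s\alpha_{ij}$. For $\theta\in\Theta_e(\fl)$ and $b=1,2$ define $\pi_b$ by
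$\theta\equiv\pi_bf^s\bmod f_b\,\cU(\fn_-)$. Thus $\pi_1=\pi_\xi(\theta)$ if $\alpha_{il}\in I(\xi)$, and $\pi_2=\pi_\xi(\theta)$ if $\alpha_{lj}\in I(\xi)$.

\begin{lem}\label{three}
One has $\pi_2=(\lambda_{lj}/\mu_{lj})^{\sigma_l\sigma_j}\pi_1$.
\end{lem}

\begin{proof}
Write $\theta=\sum_ac_af_1^af^{s-a}f_2^a$, so $\pi_1=c_0$. For $e_2=E_{lj}$ we have $[e_2,f_1]=0$, $[e_2,f]=f_1$ and
$e_2f_2v_\lambda=yv_\lambda$, where $y=\sigma_l\lambda_{lj}-(1+\sigma_l\sigma_j)/2$.
Also $\mu_{lj}=\lambda_{lj}-s\sigma_j$. We use only the equation $e_2\theta v_\lambda=0$.

Let $\sigma_i=\sigma_l=\sigma_j$. The equation gives $(a+1)(y-a)c_{a+1}=-(s-a)c_a$. Modulo $f_2\,\cU(\fn_-)$ one has $f_1^af_2^a\equiv(-1)^aa!f^a$. Hence
$$\frac{\pi_2}{\pi_1}=\sum_{a=0}^s\frac{s(s-1)\cdots(s-a+1)}{y(y-1)\cdots(y-a+1)}=\frac{y+1}{y+1-s}=\frac{\lambda_{lj}}{\mu_{lj}}.$$

Let $\sigma_i=\sigma_j=-\sigma_l$. Then $f_1,f_2$ are odd and $a\le1$. We get $c_1=sc_0/y$ and $f_1f_2\equiv f$.
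So $\pi_2/\pi_1=(y+s)/y=\mu_{lj}/\lambda_{lj}$.

Let $\sigma_i\ne\sigma_j$. Then $s=1$, $c_1=-c_0/y$ and $f_1f_2\equiv-f$. So $\pi_2/\pi_1=(y+1)/y$.
This equals $\lambda_{lj}/\mu_{lj}$ if $\sigma_l=\sigma_j$, and $\mu_{lj}/\lambda_{lj}$ otherwise.
\end{proof}

\subsection{Singular vectors for affine $\fgl_2$}
Let $\fl$ be an affine $\fgl_2$ with indices of sign $\sigma$, times a Heisenberg algebra. Let $\gamma$ be a positive real root of $\fl$ and $s>0$.
Take $\eta$ with $\eta(\gamma)=0$ and $\eta(\delta)>0$. Let $I(\gamma)$ be the set of positive roots of $\fl$ on which $\eta<0$;
it does not depend on $\eta$, and $(\gamma,\alpha)=2\sigma$ for $\alpha\in I(\gamma)$.
The construction in the next lemma is the usual one for Shapovalov elements, cf.~\cite{MFF}.

\begin{lem}\label{sl2}
There is $\theta\in\cU(\fn_-)$, depending polynomially on the weight and the level on the hyperplane $\lambda_\gamma=s\sigma$, such that
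$\theta v_\lambda$ is singular of weight $\mu=\lambda-s\gamma$, $\psi(\theta)=1$, and
$$\pi_\eta(\theta)=\prod_{\alpha\in I(\gamma)}(-1)^s\frac{\Gamma(-\sigma\mu_\alpha)}{\Gamma(-\sigma\lambda_\alpha)} .$$
\end{lem}

\begin{proof}
Each factor is a polynomial of degree $2s$. Changing the sign of the form, we may assume $\sigma=1$.
If $\gamma$ is simple, take the $s$-th power of the matrix unit of weight $-\gamma$.
Otherwise let $\alpha$ be the simple root in $I(\gamma)$, with matrix units $e,f$ of weights $\pm\alpha$.
Put $\gamma'=r_\alpha\gamma$, $\lambda'=r_\alpha\lambda$ and $\eta'=\eta\circ r_\alpha$. Then $I(\gamma)=\{\alpha\}\sqcup r_\alpha I(\gamma')$.
By induction we have the element $\theta'$ for $\gamma'$ and $\lambda'$.

Suppose that $x=-\lambda_\alpha$ is a positive integer, and put $y=-\mu_\alpha=x+2s$. Such $\lambda$ are Zariski dense in the hyperplane.
Let $v$ generate $M(\lambda')$. Then $f^xv$ generates a submodule $M(\lambda)$, and the quotient is integrable for $\fsl_2=\langle e,f\rangle$.
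The vector $f^y\theta'v$ is singular and has negative $\fsl_2$-weight, so it lies in $M(\lambda)$. Define $\theta$ by $\theta f^x=f^y\theta'$.
Then $\psi(\theta)=1$. Moving $f^y$ to the right shows that $\theta$ depends polynomially on $\lambda$.

Write $\fn_-=\CC f\oplus\fm$, where $\fm$ is the sum of the other root spaces. As an $\fsl_2$-module, $M(\lambda')$ is the tensor product of
the integrable module $\cU(\fm)$ and the Verma module $\CC[f]v$. Write
$$\theta'v=\sum_aw_a\otimes f^av,\qquad f^{y-1}\theta'v=\sum_az_a\otimes f^av .$$
Let $S=\exp(f)\exp(-e)\exp(f)$. In the integrable quotient one has $Sv=f^{x-1}v/(x-1)!$ and $S\theta'v=f^{y-1}\theta'v/(y-1)!$.
Comparing the coefficients of $f^{x-1}v$, we get $z_{x-1}=\frac{\Gamma(y)}{\Gamma(x)}Sw_0$.

The vector $f\cdot\sum_{a<x}z_a\otimes f^av$ lies in $M(\lambda)$, so it equals $z_{x-1}\otimes f^xv$. The remaining terms of $f^y\theta'v$ lie in $fM(\lambda)$.
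Therefore $\theta\equiv z_{x-1}\bmod f\,\cU(\fn_-)$, while $\theta'\equiv w_0\bmod\cU(\fn_-)f$.
Since $\eta(\alpha)<0<\eta'(\alpha)$, this gives $\pi_\eta(\theta)=\pi_\eta(z_{x-1})$ and $\pi_{\eta'}(\theta')=\pi_{\eta'}(w_0)$.
Finally, $S$ sends the matrix unit of weight $-\gamma'$ to minus the matrix unit of weight $-\gamma$. So $\pi_\eta(Sw_0)=(-1)^s\pi_{\eta'}(w_0)$, and
$\pi_\eta(\theta)=(-1)^s\frac{\Gamma(y)}{\Gamma(x)}\pi_{\eta'}(\theta')$, as required.
\end{proof}

\subsection{The equivalence for affine $\fgl_2$}
Let $\fl,\ol\fl,\fp,C$ be as in the case $\delta\in V$ of Proposition~\ref{regular}. By Lemma~\ref{sl2}, $\psi$ is non-zero on each line
$\Theta_e(\fl)$ and $\Theta_e(\ol\fl)$. The following statement is the rank two case of~\cite{F2}, together with the normalization which we need.
For the use of the Whittaker functor compare~\cite{B}.

\begin{prop}\label{dihedral}
The matching $\nu^\psi$ between $\fl$ and $\ol\fl$ which preserves $\psi$ is regular at $\fp$.
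\end{prop}

\begin{proof}
Write $\mu\preceq\lambda$ if a descending chain of edges in $C$ leads from $\lambda$ to $\mu$. Over the residue field of $R_\fp$, the multiplicity
$[M(\lambda):L(\mu)]$ is $1$ if $\mu\preceq\lambda$ and $0$ otherwise. This is the case of affine $\fsl_2$ of the theorems in~\cite{KK} and~\cite{KT};
the Kazhdan-Lusztig polynomials of a dihedral group are equal to $1$. Fix $\omega$. By (O1), $P(\mu)$ has a flag with one copy of each $M(\lambda)$ such that
$\mu\preceq\lambda\le\omega$. This set of weights is the same for $\fl$ and $\ol\fl$.

Let $\Wh(M)$ be the space of $\psi$-twisted coinvariants of $\fn_-$. This functor is exact on modules with Verma flags. It sends $M(\lambda)$ to $R_\fp$,
and a homomorphism given by $\theta$ to $\psi(\theta)$. Choose $w\in\Wh(P(\mu))$ which maps to $1\in\Wh(M(\mu))$. Evaluation at $w$ is a map
$\Hom(P(\mu),M)\to\Wh(M)$. For $M=M(\lambda)$ with $\mu\preceq\lambda\le\omega$ both sides are free of rank one.
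Over the residue field, Lemma~\ref{sl2} gives a map $M(\mu)\to M(\lambda)$ with $\psi=1$, so the evaluation is bijective.
By exactness it is bijective for $M=P(\mu)$. Thus $w$ generates $\Wh(P(\mu))$ over $\End P(\mu)$.

The components of $w$ give bases of the lines $V_\lambda(P(\mu))$, and so identify $P(\mu)\otimes K$ with $\bigoplus M(\lambda)$.
Let $\fq\subset\fp$ have height one. The module $P(\mu)_\fq$ is projective. So it is the direct sum of a non-split extension $E(\theta)$ for each $\fq$-edge with both ends in the flag,
and of Verma modules for the remaining weights. One has $\Wh(E(\theta))=\{(x,y)\mid x\equiv\psi(\theta)y\bmod\fq\}$, and $w$ generates this module over $\End E(\theta)$.
Hence, in our bases, the summands of $P(\mu)_\fq$ are exactly the $E(\theta)$ with $\psi(\theta)=1$ and the standard lattices $M(\lambda)$.
The same description holds for $\ol P(\mu)$. Therefore $\Phi_{\nu^\psi}(P(\mu))\cong\ol P(\mu)$.

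Since $\Phi_{\nu^\psi}$ is fully faithful, its restriction to the projectives extends to an equivalence $\Psi$ between the $C$-summands of the categories of modules with weights $\le\omega$.
The module $M(\mu)$ is the quotient of $P(\mu)$ by the images of all maps from the $P(\lambda)$, $\lambda>\mu$. So $\Psi$ and its inverse preserve Verma modules and Verma flags.
For $M$ with a Verma flag, a projective presentation shows that $\Psi(M)_\fq=\Phi_{\nu^\psi,\fq}(M_\fq)$ for each $\fq$ of height one.
Thus $\Psi(M)=\Phi_{\nu^\psi}(M)$. As $\omega$ is arbitrary, $\nu^\psi$ is regular.
\end{proof}

\end{document}
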